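\documentclass{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Gv}{G^\vee}
\newcommand{\Go}{{G_{\mathbf O}}}
\newcommand{\Gr}{\mathcal{G}r}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Sat}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\ubk}{\underline{\bk}}
\newcommand{\wey}{\mathrm{M}}
\newcommand{\cow}{\mathrm{N}}
\newcommand{\til}{\mathrm{T}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\la}{\langle}
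\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Perv}{Perv}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[The Mirkovi\'c--Vilonen conjecture at bad primes]{Torsion on the affine Grassmannian and\\ the Mirkovi\'c--Vilonen conjecture at bad primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each stratum of the affine Grassmannian, we determine exactly which primes occur as torsion in the stalks of the integral standard perverse sheaves along that stratum. It follows that the Mirkovi\'c--Vilonen conjecture, known at good primes, also holds at a bad prime on certain connected components, and fails along every stratum of the others. We also show that all the torsion is killed by one explicit integer depending only on the root system, and that in every characteristic the tilting sheaves of sufficiently regular highest weight are parity sheaves.
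\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Fix a connected complex reductive group $G$, with root system $\Phi$, affine Grassmannian $\Gr$, and Langlands dual group $\Gv$. For $\bk$ a field or $\Z$, the geometric Satake equivalence~\cite{mv}
\[
\Sat:\Rep(\Gv_\bk)\xrightarrow{\sim}\Perv_\Go(\Gr,\bk)
\]
takes the Weyl module of highest weight $\lambda$ to the standard perverse sheaf $\cI_!(\lambda,\bk)$. Mirkovi\'c and Vilonen conjectured that the stalks of $\cI_!(\lambda,\Z)$ are torsion-free \cite[Conjecture~13.3]{mv}. Juteau~\cite{juteau} found counterexamples at bad primes. Achar and Rider~\cite{ar}, building on~\cite{jmw2}, ruled out $p$-torsion for $p$ outside a small explicit set, and Mautner and Riche~\cite{mr} extended this to all good primes.

These results leave open where the torsion at a bad prime occurs, and how large it can be. We answer the first question stratum by stratum. Each connected component of $\Gr$ contains a unique closed orbit $\Gr_\omega$, where $\omega$ is a minuscule or central dominant coweight. Let $\Phi_\omega\subset\Phi$ be the system of roots orthogonal to $\omega$.

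\begin{thm}\label{thm:main}
Let $\mu$ be a dominant coweight, let $\Gr_\omega$ be the closed orbit in the component containing $\Gr_\mu$, and let $p$ be any prime. The following are equivalent:
\begin{enumerate}
\item $p$ is good for $\Phi_\omega$ {\normalfont(see Table~\ref{tab:primes})}.
\item No $\cI_!(\lambda,\Z)$ has $p$-torsion in any stalk on this component.
\item No $\cI_!(\lambda,\Z)$ has $p$-torsion in its stalks along $\Gr_\mu$.
\end{enumerate}
\end{thm}

\begin{table}[t]
\begin{tabular}{l|c|c}
Type of $G$ & $\omega=0$ & $\omega\ne0$\\ \hline
$A_n$ & none & none\\
$B_n$ ($n\ge3$) & $2$ & $2$\\
$C_n$ ($n\ge2$), $D_4$ & $2$ & none\\
$D_n$ ($n\ge5$) & $2$ & $2$ (vector), none (spin)\\
$E_6$ & $2,3$ & $2$\\
$E_7$ & $2,3$ & $2,3$\\
$E_8$ & $2,3,5$ & \\
$F_4$, $G_2$ & $2,3$ & \\ \hline
\end{tabular}
\bigskip
\caption{Bad primes of $\Phi_\omega$, for $G$ simple and adjoint}\label{tab:primes}
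\end{table}

In particular, the original integral conjecture is true on the spin components in types $C_n$ and $D_n$. In the other direction, Juteau's examples come from minimal nilpotent orbits, which appear only at singular $\mu$, whereas Theorem~\ref{thm:main} produces torsion at regular $\mu$ as well. It also covers the pairs $(F_4,3)$ and $(G_2,2)$, which are not on his list.

For the second question we give a uniform bound, with no hypothesis on $G$ or $p$. Let $h$ be the largest Coxeter number of a component of $\Phi$.

\begin{thm}\label{thm:bound}
\begin{enumerate}
\item Let $q\ge 2h-2$ be a power of $p$. Then $q^{|\Phi^+|}$ annihilates the $p$-primary torsion in every stalk of every $\cI_!(\lambda,\Z)$.
\item Fix $\beta$ in the coroot lattice. For all $\lambda$ far enough from the walls of the dominant chamber, the stalks of $\cI_!(\lambda,\Z)$ along $\Gr_{\lambda-\beta}$ are torsion-free.
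\end{enumerate}
\end{thm}

Since only bad primes contribute, a single integer depending on $\Phi$ kills all the torsion. The bound in part~(1) is not optimal (see Remark~\ref{rmk:exponent}), and we have not determined the exact exponent. In good characteristic, the stable stalks of part~(2) appear in the work of Achar, Dhillon and Riche on Zastava spaces~\cite{adr}.

\subsection{The constructible side}

Put $\mathbf K=\C((t))$ and $\mathbf O=\C[[t]]$, so that $\Gr=G_{\mathbf K}/\Go$. Fix a maximal torus and a Borel subgroup $T\subset B=TU$, with Weyl group $W$ and Iwahori subgroup $I\subset\Go$. We write $\bX\supset\bX^+$ for the coweights and the dominant coweights, $Q^\vee$ for the coroot lattice, and $\rho$, $\rho^\vee$ for the half-sums of the positive roots and coroots. A coweight $\mu$ gives a point $t^\mu\in\Gr$, with $\Go$-orbit $\Gr_\mu$.

The Weyl and induced modules are $\wey(\lambda)$ and $\cow(\lambda)$. Over a field, the indecomposable tilting modules are $\til(\lambda)$. Their images under $\Sat$ are $\cI_!(\lambda)$, $\cI_*(\lambda)$ and $\cT(\lambda)$. As in~\cite{ar}, the torsion question is tied to whether $\cT(\lambda)$ is a parity sheaf in the sense of~\cite{jmw}.

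\begin{thm}\label{thm:parity}
Let $\bk=\F_p$.
\begin{enumerate}
\item The sheaves $\cT(\lambda)$ on the component containing $\Gr_\omega$ are all parity if and only if $p$ is good for $\Phi_\omega$.
\item Let $q\ge2h-2$ be a power of $p$. If $\la\alpha,\lambda\ra\ge q-1$ for every simple root $\alpha$, then $\cT(\lambda)$ is parity.
\end{enumerate}
\end{thm}

The passage from tilting sheaves to standard sheaves in~\cite{ar} uses perverse-coherent sheaves and needs good characteristic. We replace it by a short topological argument that works for every $p$. To produce torsion we use Smith theory, following an idea of Treumann~\cite{treumann}: at a bad prime, we localize to a subgroup of $G$ of type $A_{p-1}^m$.

\subsection{The algebraic side}

Theorem~\ref{thm:bound} rests on an integral computation of $\Ext$-groups. Let $\delta$ be the skyscraper sheaf at $t^0$, and let $\Sat(\Z[\Gv])$ be the ind-object attached to the regular representation.

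\begin{thm}\label{thm:ext}
Let $G$ be semisimple and adjoint, and let $A=\Ext^\bullet_\Go(\delta,\Sat(\Z[\Gv]))$. Then $\fg:=A^2$ is a $\Gv_\Z$-lattice in the adjoint representation, and $A\cong\Sym_\Z(\fg)$.
\end{thm}

Over $\C$ this is known by work of Ginzburg, Arkhipov--Bezrukavnikov--Ginzburg and Bezrukavnikov--Finkelberg \cite{gin,abg,bf}, and we use that case. For versions in good characteristic, see~\cite{ar2,riche}. The idea of our proof is that a lowest-degree defect in $A$ would be a $\Gv$-module each of whose weights is either positive or negative. Weyl group symmetry then reduces the question to rank one.

\subsection{Outline of the paper}

Section~\ref{sec:background} collects the results we quote. In \S\ref{sec:resolution} we pass from tilting sheaves to standard sheaves, and in \S\ref{sec:minuscule} we treat the components on which a bad prime causes no torsion. Theorem~\ref{thm:ext} is proved in \S\ref{sec:ext}. Section~\ref{sec:smith} produces torsion, and is independent of \S\S\ref{sec:resolution}--\ref{sec:ext}. The remaining theorems are deduced in \S\ref{sec:proofs}.

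\section{Background on tilting modules and parity sheaves}
\label{sec:background}

Except in \S\ref{sec:ext}, the coefficients are $\bk=\F_p$ unless we say otherwise.

\subsection{The Satake category}

We use the following facts from~\cite{mv}. The sheaf $\cI_*(\lambda,\Z)$ is Verdier dual to $\cI_!(\lambda,\Z)$, and both commute with derived change of coefficients. For the semi-infinite orbit $S_\nu=U_{\mathbf K}t^\nu$, the group $H_c^\bullet(S_\nu,\Sat V)$ is the weight space $V_\nu$, placed in degree $\la2\rho,\nu\ra$. More generally, hyperbolic localization to a Levi subgroup corresponds, up to shift, to restriction of representations.

A stalk at $t^\mu$ has the \emph{expected parity} if it is concentrated in degrees congruent to $\la2\rho,\mu\ra$ modulo $2$. This parity is constant on each component. Over $\mathbb Q$ all stalks of spherical perverse sheaves have the expected parity~\cite{lusztig}. So if $V$ is a $\Gv_\Z$-lattice, the universal coefficient theorem shows that
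\begin{equation}\label{eqn:uct}
\text{$(\Sat V)_{t^\mu}$ has no $p$-torsion}\iff\text{$\Sat(V\otimes\F_p)_{t^\mu}$ has the expected parity.}
\end{equation}
Over any field, the Euler characteristic of $(\Sat V)_{t^\mu}$ is $(-1)^{\la2\rho,\mu\ra}\dim V_\mu$. Indeed, by additivity this reduces to Weyl modules, and hence to characteristic zero.

\subsection{Tilting modules}

See \cite[Chapters II.4 and II.E]{jantzen} for the following. Modules with a good filtration, and tilting modules, are preserved by tensor products and by restriction to Levi subgroups (Mathieu). A Weyl module has a finite right resolution by tilting modules. A module with a finite left resolution by modules with good filtrations has a good filtration.

Let $L$ be a standard Levi subgroup, and let $V$ be a tilting module whose weights are all ${}\le\kappa$. Its \emph{truncation} is the sum of its weight spaces $V_\nu$ with $\nu\in\kappa+Q^\vee_L$. Truncation commutes with tensor products, when the bounds $\kappa$ are added. By Donkin \cite[Proposition~1.5]{donkin}, it sends $\til(\nu)$ to $\til_L(\nu)$ if $\nu\in\kappa+Q_L^\vee$, and to zero otherwise. Hence:
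\begin{equation}\label{eqn:trunc}
\text{if $\til_L(\nu)$ is a summand of the truncation of $V$, then $\til(\nu)$ is a summand of $V$.}
\end{equation}

\subsection{Parity sheaves}

A complex is \emph{$*$-even} if its stalks vanish in odd degrees, and \emph{even} if its costalks do too. A \emph{parity} complex is the direct sum of an even complex and a shift of one. The stalks of a perverse parity complex have the expected parity.

Let $Y$ be a smooth projective variety on which the product of $T$ with the loop rotation torus acts with finitely many fixed points, and let $f:Y\to\Gr$ be equivariant. Then each $f^{-1}(t^\nu)$ and each $f^{-1}(S_\nu)$ is a union of Bia\l ynicki-Birula cells \cite[\S2]{jmw2}. So if $f$ is also $\Go$-equivariant, then $f_*\ubk_Y$ is even, and its nonzero perverse cohomology sheaves on a component lie in degrees of the expected parity. For instance, convolution products of the sheaves $\cT(\omega)$, with $\omega$ minuscule, are parity.

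We call $f_*\ubk_Y$ a \emph{Bott--Samelson sheaf} if $Y=\Go\times^IY'$, where $Y'$ is a Bott--Samelson variety for $\Gr$. Every $\overline{\Gr_\lambda}$ is the support of such a sheaf.

\begin{thm}[{\cite[\S4]{bgmrr}}]\label{thm:bgmrr}
In any characteristic, the perverse cohomology sheaves of a $\Go$-constructible parity complex on $\Gr$ are tilting.
\end{thm}

This is proved in~\cite{bgmrr} for \'etale sheaves over a field of positive characteristic. It is a statement about Bott--Samelson sheaves and the stratified category, so it transfers to our setting by \cite[\S6.1]{bbd}.

\begin{thm}[{\cite[Theorem~1.8 and Proposition~3.3]{jmw2}, \cite[Corollary~1.6]{mr}}]\label{thm:good}
If $p$ is good for $\Phi$, the indecomposable $\Go$-constructible parity complexes are the shifts of the $\cT(\lambda)$.
\end{thm}

\section{Resolutions by parity sheaves}
\label{sec:resolution}

The next result implies the main implication of~\cite{ar}. Its proof is modelled on the construction of Wakimoto filtrations in~\cite{ab}.

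\begin{prop}\label{prop:resolution}
Let $0\to\cF\to\cE^0\to\dots\to\cE^n\to0$ be an exact sequence of spherical perverse sheaves in which every $\cE^i$ is parity. Then all stalks of $\cF$ have the expected parity.
\end{prop}

\begin{proof}
We work on one component, and in this proof ``even'' refers to its expected parity. Let $X$ be a finite union of Schubert varieties containing all the supports. For $w$ in the affine Weyl group, let $D_w$ be the extension by zero of the constant sheaf on $IwI/I$.

Let $\lambda\in Q^\vee$ be dominant, and put $U_\lambda=t^{-\lambda}U_{\mathbf O}t^\lambda$, so that $It^\lambda I/I=t^\lambda U_\lambda I/I$. Let $\cG$ be a spherical perverse sheaf on $X$, and let $\cG^\dagger$ be its transform under $g\mapsto g^{-1}$. By base change,
\[
H^\bullet\big((D_{t^\lambda}\star\cG)_{t^\nu}\big)\cong H_c^\bullet(t^{\lambda-\nu}U_\lambda t^0,\cG^\dagger).
\]
The groups $U_\lambda$ exhaust $U_{\mathbf K}$. We can therefore fix $\lambda$ such that the right side equals $H_c^\bullet(S_{\lambda-\nu},\cG^\dagger)$ for all $\nu$ and all $\cG$. Every stalk of $D_{t^\lambda}\star\cG$ is then an exact functor of $\cG$.

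Choose a reduced expression $t^\lambda=s_m\cdots s_1$, and put $w_j=s_j\cdots s_1$. Let $\mathscr K$ be the class of $\cG$ such that $D_{w_j}\star\cG$ is $*$-even for $0\le j\le m$. It contains the $\cE^i$. Indeed, $I$-equivariant parity sheaves are summands of convolutions of the sheaves $B_s=\ubk_{P_s/I}$, where $P_s$ is a minimal parahoric subgroup, and right convolution with $B_s$ and pushforward to $\Gr$ preserve $*$-evenness \cite[\S4.1]{jmw}. So it suffices to show that the kernel of a surjection $\cG\to\cG'$ in $\mathscr K$ lies in $\mathscr K$. This holds provided that each map $D_{w_j}\star\cG\to D_{w_j}\star\cG'$ is surjective on the cohomology of stalks.

For $j=m$ we have just seen this. Assume it for $sw=w_j$, where $s=s_j$ and $w=w_{j-1}$. Since $B_s\star D_w\cong B_s\star D_{sw}[2]$, there is a distinguished triangle
\[
D_{sw}\star\cG\to B_s\star D_{sw}\star\cG[2]\to D_w\star\cG\to.
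\]
A stalk of the middle term is the cohomology of a complex on $P_s/I=\PP^1$ that is constructible with respect to a point and its complement. It is therefore a natural extension of two stalks of $D_{sw}\star\cG$, with even shifts. Hence $\cG\to\cG'$ is surjective on the stalks of the middle term. All three terms are $*$-even, so the stalks of the middle term surject onto those of the last term, for both $\cG$ and $\cG'$. The claim for $w$ follows.
\end{proof}

\section{Tensor powers of minuscule modules}
\label{sec:minuscule}

In this section $\Gv$ is simply connected, and we are in one of two cases:
\begin{enumerate}
\item[(i)] $\Gv=\mathrm{Spin}_N$ with $N\ge5$, $p=2$, and $\Lambda$ is the set of dominant weights with non-integral coordinates;
\item[(ii)] $\Gv$ has type $E_6$, $p=3$, and $\Lambda$ is the set of dominant weights outside $Q^\vee$.
\end{enumerate}
Let $\Omega\subset\Lambda$ be the set of minuscule elements. They have the same height, which is the least height in $\Lambda$. Call a module \emph{reachable} if it is a direct sum of summands of nonempty tensor products of the $\til(\omega)$ with $\omega\in\Omega$. Generating tilting modules in this way is the method of~\cite{jmw2}.

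\begin{prop}\label{prop:reachable}
For every $\lambda\in\Lambda$, the module $\til(\lambda)$ is reachable. In particular, $\cT(\lambda)$ is parity.
\end{prop}

\begin{proof}
We first treat the fundamental weights in $\Lambda$, and the weights $\omega+\varpi$ with $\omega\in\Omega$ and $\varpi\notin\Lambda$ fundamental. We use~\eqref{eqn:trunc}, together with the fact that any module $V$ is a summand of $V\otimes V^*\otimes V$.

In case (i), the fundamental weights in $\Lambda$ lie in $\Omega$. The weight $\omega+\varpi$ is obtained from $\omega=(\frac12,\dots,\frac12,\pm\frac12)$ by adding $1$ to the first $j$ coordinates, for some $j$. Let $L$ be obtained by deleting the first $j$ nodes. The truncation of $\til(\omega)$ is a spin or half-spin module $V$ of $\mathrm{Spin}_{N-2j}$. Its dual is the truncation of some $\til(\omega')$ with $\omega'\in\Omega$. So the truncation of $\til(\omega)\otimes\til(\omega')\otimes\til(\omega)$ has a summand $V$ on which the first $j$ coordinates equal $\frac32$. This summand is $\til_L(\omega+\varpi)$.

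In case (ii) we use Bourbaki's numbering. Up to the diagram automorphism, the weights to be treated are $\varpi_3$, $\varpi_1+\varpi_2$ and $\varpi_1+\varpi_4$. Write $V=\til(\varpi_1)$.
\begin{itemize}
\item $\varpi_3=2\varpi_1-\alpha^\vee_1$. Truncate $V^{\otimes2}$ to the node $1$, and note that $\bigwedge^2\bk^2$ is a summand of $(\bk^2)^{\otimes2}$.
\item $\varpi_1+\varpi_2=2\varpi_1+\varpi_6-(\alpha^\vee_1+\alpha^\vee_3+\alpha^\vee_4+\alpha^\vee_5+\alpha^\vee_6)$. Truncate $V\otimes V^*\otimes V$ to these five nodes, and note that $\bk^6$ is a summand of $\bk^6\otimes(\bk^6)^*\otimes\bk^6$.
\item $\varpi_1+\varpi_4=4\varpi_1-2\alpha^\vee_1-\alpha^\vee_3$. Truncate $V^{\otimes4}$ to the nodes $1,3$. Since $(\bk^3)^*$ is a summand of $(\bk^3)^{\otimes2}$, the module $\bk^3$ is a summand of $(\bk^3)^{\otimes4}$.
\end{itemize}

Now we argue by induction on the height of $\lambda$. If $\lambda$ is a sum of fundamental weights lying in $\Lambda$, then $\til(\lambda)$ is a summand of a tensor product of reachable modules. Otherwise $\lambda=\lambda'+\varpi$, with $\lambda'\in\Lambda$ and $\varpi\notin\Lambda$ fundamental. By induction, $\til(\lambda')$ is a summand of $X\otimes\til(\omega)$, where $\omega\in\Omega$ and $X$ is reachable or trivial. So $\til(\lambda)$ is a summand of $X\otimes\til(\omega)\otimes\til(\varpi)$. The summands of $\til(\omega)\otimes\til(\varpi)$ are $\til(\omega+\varpi)$ and certain $\til(\nu)$, with $\nu\in\Lambda$ of smaller height than $\lambda$. All of these are reachable.
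\end{proof}

\section{Ext-groups on the affine Grassmannian over the integers}
\label{sec:ext}

In this section $G$ is semisimple and adjoint, and until \S\ref{subsec:steinberg} the coefficients are $\Z$. A \emph{lattice} is a $\Gv$-module that is free of finite rank over $\Z$. A statement holds for \emph{large} $\lambda$ if it holds once all $\la\alpha,\lambda\ra$, for $\alpha$ simple, exceed some constant. The constant may depend on degrees and modules fixed beforehand, but not on other variable weights.

\subsection{Preliminaries}

Put $E^i(V,V')=\Hom_{D_\Go(\Gr)}(\Sat V,\Sat V'[i])$, and extend this to direct limits in $V'$. Then $A^i=E^i(\Z,\Z[\Gv])$. Convolution makes $A$ a graded ring, on which $\Gv$ acts by right translation. We have $A^0=\Z$ and $A^1=0$. By \cite[\S7]{abg} or~\cite{bf}, $A\otimes\C$ is the symmetric algebra on the adjoint representation, placed in degree $2$.

For lattices $V$ and $V'$, apply $E^\bullet(\Z,-)$ to the Hochschild resolution of $V'\otimes V^*$. This gives a spectral sequence
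\begin{equation}\label{eqn:ss}
\Ext^a_{\Gv}(V,V'\otimes A^b)\Longrightarrow E^{a+b}(V,V').
\end{equation}
Its edge maps $E^i(V,V')\to\Hom_{\Gv}(V,V'\otimes A^i)$ turn composition and convolution into multiplication in $A$.

Let $B^\vee$ be the negative Borel subgroup, and let $M$ be a finitely generated $B^\vee$-module. Suppose that $\lambda+\nu$ is dominant for every weight $\nu$ of $M$. By Kempf's vanishing theorem, $\ind(\lambda\otimes M)$ is filtered by the modules $\cow(\lambda+\nu)\otimes M_\nu$. Hence for all $\mu\in\bX^+$,
\begin{equation}\label{eqn:stable}
\Hom_{\Gv}(\wey(\mu),\ind(\lambda\otimes M))=M_{\mu-\lambda},
\qquad\Ext_{\Gv}^{>0}(\wey(\mu),\ind(\lambda\otimes M))=0.
\end{equation}
The first isomorphism is evaluation on a highest weight vector, and is natural in $M$. If $M$ is a $\Gv$-module, then $\ind(\lambda\otimes M)=\cow(\lambda)\otimes M$.

Let $j_\kappa$ be the inclusion of $\Gr_\kappa$. Write $C^i_\kappa(V)$ for the cohomology of $(j_\kappa^!\Sat V)_{t^\kappa}$ in degree $i-\dim\Gr_\kappa$, and put $C^i_\kappa(\lambda)=C_\kappa^i(\cow(\lambda))$. These groups vanish for $i<0$, and $C_\kappa^0(V)=\Hom_{\Gv}(\wey(\kappa),V)$. We need three further facts.
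\begin{enumerate}
\item[(C1)] $C^\bullet_\lambda(\lambda)=\Z$, and $C_\kappa^\bullet(\lambda)=0$ unless $\kappa\le\lambda$. For $\kappa<\lambda$, the groups $C^0_\kappa(\lambda)$ and $C^1_\kappa(\lambda)$ vanish, and they do so with coefficients in any field. Hence $C_\kappa^2(\lambda)$ is torsion-free.
\item[(C2)] The odd groups $C^{2n+1}_\kappa(\lambda)$ are torsion. For large $\lambda$, the rank of $C^{2n}_\kappa(\lambda)$ is the number of ways to write $\lambda-\kappa$ as an unordered sum of $n$ positive coroots. This is the Lusztig--Kato formula~\cite{lusztig,kato}, in which only the term of $1\in W$ survives for large $\lambda$.
\item[(C3)] If $\lambda-\kappa=k\alpha^\vee$ with $\alpha$ simple and $k\ge0$, then $C_\kappa^\bullet(\lambda)$ is $\Z$, in degree $2k$. By the Levi lemma of \cite[\S3]{mov} this reduces to type $A_1$, where there is no torsion~\cite{ar}.
\end{enumerate}

\begin{lem}\label{lem:weights}
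Let $\Gamma\subset\bX$ be nonempty and $W$-stable. If every $\nu\in\Gamma$ satisfies $\nu\ge0$ or $\nu\le0$, then $\Gamma$ contains $-k\alpha^\vee$ for some simple root $\alpha$ and some integer $k\ge0$.
\end{lem}

\begin{proof}
If $\nu\in\Gamma$ is not proportional to a coroot, it is orthogonal to a regular element of $\mathbb R\Phi$. After conjugating we may assume that this element is dominant, which contradicts the hypothesis. So $\nu$ is conjugate to a multiple of a simple coroot.
\end{proof}

\begin{lem}\label{lem:filtration}
Let $d\ge2$. Suppose that for $i<d$ and large $\lambda$, all $C^i_\kappa(\lambda)$ are torsion-free.
\begin{enumerate}
\item For large $\lambda$ and $\mu$, the group $E^d(\wey(\mu),\cow(\lambda))$ has a finite filtration with subquotients
\[
H^a(BT)\otimes C^j_\kappa(\mu)\otimes C^l_\kappa(\lambda),\qquad a+j+l=d.
\]
If $d$ is even and $P$ is a fixed lattice, then $E^{d-2}(\wey(\mu),\cow(\lambda)\otimes P)$ has an analogous filtration. A morphism $\Sat(\cow(\lambda)\otimes P)\to\cI_*(\lambda)[2]$ respects these filtrations, and acts on the subquotients through the last factor.
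\item For large $\lambda$ and every $\mu$, the map $E^d(\wey(\mu),\cow(\lambda))\to C_\mu^d(\lambda)$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
Filter the complex computing $E^\bullet(\wey(\mu),V)$ by strata. Let $L_\kappa$ be the centralizer of $\kappa$. The stratum $\Gr_\kappa$ contributes the cohomology of $BL_\kappa$, with coefficients in the derived tensor product of the complexes computing $C^\bullet_\kappa(\mu)$ and $C^\bullet_\kappa(V)$. Refine the filtration using the skeleta of $BL_\kappa$.

Take $V=\cow(\lambda)$, and first let $\kappa\notin\{\lambda,\mu\}$. By (C1), only terms with $j,l\ge2$ occur, and the $\mathrm{Tor}$ terms lie in degrees ${}\ge d+2$. So in total degree ${}\le d+1$ we have $j,l<d$. By (C2), such a term vanishes unless $\kappa$ is within a bounded distance of $\mu$, and then $L_\kappa=T$. These terms are free and lie in even degrees.

If $\mu\le\lambda$ or $\lambda\le\mu$, there is one more stratum, which is open in the intersection of the supports. Its terms with $j,l<d$ are again free and even. Its terms with $j\ge d$ or $l\ge d$ receive no differential from total degree ${}\le d$. Thus every differential leaving total degree ${}\le d$ has a torsion-free target. It vanishes rationally by parity, so it vanishes. This proves the first assertion of~(1), and also (2) for large $\mu$.

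The module $\cow(\lambda)\otimes P$ is filtered by induced modules with large highest weights. So for this module, all terms of total degree ${}\le d-1$ are free and even. The rest of (1) follows.

Finally, suppose that $\mu\le\lambda$ and that $\mu$ is not large in the sense just used. After increasing the constant for $\lambda$, the height of $\lambda-\mu$ is so big that $C^l_\kappa(\lambda)=0$ for all $\kappa\le\mu$ and $l<d$. The strata with $\kappa<\mu$ then contribute only in degrees ${}\ge d+2$, and the map in (2) is an isomorphism.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ext}}

We prove the following statements by induction on $d$.
\begin{enumerate}
\item[$(a_d)$] $A^d$ is a lattice. It is zero for $d$ odd, and equals $\Sym^n\fg$ for $d=2n$.
\item[$(b_d)$] For large $\lambda$, all $C^d_\kappa(\lambda)$ are torsion-free.
\item[$(c_d)$] If $d\ge2$, then for large $\lambda$, all the maps $\eta:C^{d-2}_\kappa(\cow(\lambda)\otimes P)\to C^d_\kappa(\lambda)$ are surjective.
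\end{enumerate}
Here $P$ and $\eta\in E^2(P,\Z)$ will be chosen in Step~2. The cases $d=0,1$ are clear, so let $d\ge2$. By~\eqref{eqn:ss}, \eqref{eqn:stable} and induction, for large $\lambda$ and all $\mu$ we have
\begin{equation}\label{eqn:edge}
E^d(\wey(\mu),\cow(\lambda))=\Hom_{\Gv}(\wey(\mu),\cow(\lambda)\otimes A^d).
\end{equation}

\emph{Step 1. The group $A^d$ is torsion-free.} Otherwise it has a nonzero finitely generated torsion submodule $M$. Let $\nu$ be a weight of $M$, let $\lambda$ be large, and put $\mu=\lambda+\nu$. Then $M_\nu$ embeds in the group~\eqref{eqn:edge}. In Lemma~\ref{lem:filtration}(1), the only subquotients that can have torsion are $C_\mu^d(\lambda)$ and $C_\lambda^d(\mu)$. So $\nu\le0$ or $\nu\ge0$, and by (C3), $\nu$ is not a multiple of a simple coroot. This contradicts Lemma~\ref{lem:weights}.

If $d$ is odd, we conclude that $A^d=0$. Then $C_\mu^d(\lambda)=0$ by~\eqref{eqn:edge} and Lemma~\ref{lem:filtration}(2), and the induction step is complete. From now on, let $d=2n$.

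\emph{Step 2. The choice of $\eta$, when $d=2$.} The module $\fg=A^2$ is torsion-free and has finitely many weights. By~\eqref{eqn:stable}, each weight space is one of the groups~\eqref{eqn:edge}, so $\fg$ is a lattice. Represent generators of $\fg$ by classes in $E^2(\Z,M)$, for a lattice $M\subset\Z[\Gv]$. Together they define a class $\eta\in E^2(P,\Z)$, where $P$ is a sum of copies of $M^*$. Its edge image $P\to\fg$ is surjective.

\emph{Step 3. We have $A^d=A^{d-2}\cdot\fg$.} We may assume that $d\ge4$. If the claim fails, let $M$ be a nonzero finitely generated submodule of $A^d/A^{d-2}\fg$. With $\nu$, $\lambda$ and $\mu$ as in Step~1, the group $M_\nu$ embeds in the cokernel of
\begin{equation}\label{eqn:eta}
\eta:E^{d-2}(\wey(\mu),\cow(\lambda)\otimes P)\to E^d(\wey(\mu),\cow(\lambda)).
\end{equation}
By $(c_l)$, this map is surjective on the subquotients of Lemma~\ref{lem:filtration}(1) with $0<l<d$. Those with $l=0$ have $\kappa=\lambda\le\mu$, and the one with $l=d$ has $\kappa=\mu\le\lambda$. So $\nu\ge0$ or $\nu\le0$. By Lemma~\ref{lem:weights} we may assume that $\mu=\lambda-k\alpha^\vee$ with $\alpha$ simple and $k\ge0$. We will reach a contradiction by showing that~\eqref{eqn:eta} is then surjective. Only the contribution of the open stratum $\Gr_\mu$ remains to be considered.

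If $k=0$, this contribution is $H^d(BT)$. The map induced by $\eta$ on the open stratum is $H^\bullet(BT)$-linear. Its image contains $H^2(BT)$ by Step~2, so it contains $H^d(BT)$.

If $k>0$, then by (C3) it suffices to show that
\[
\eta^k:(P^{\otimes k})_{-k\alpha^\vee}=C^0_\mu(\cow(\lambda)\otimes P^{\otimes k})\to C_\mu^{2k}(\lambda)\cong\Z
\]
is surjective. Let $\tau:C^i_\mu(V)\to H^{i+\la2\rho,\mu\ra}(\Gr,\Sat V)\subset V$ be the map from the costalk at $t^\mu$ to global cohomology. For $i=0$, it is evaluation on a highest weight vector. On $C^{2k}_\mu(\lambda)$ it takes values in $\cow(\lambda)_\lambda=\Z$. There it is surjective, because it is dual to the restriction to $t^\mu$ of global sections of the lowest cohomology sheaf of $\cI_!(\lambda)$, which is the constant sheaf on $\overline{\Gr_\lambda}$.

Let $\psi:P\to\Z$ be the map induced by $\eta$ on global cohomology. Since global cohomology is monoidal, $\tau\circ\eta^k=\psi^{\otimes k}$. For $k=1$ this map is surjective by $(c_2)$, so $\psi(P_{-\alpha^\vee})=\Z$. Hence $\psi^{\otimes k}$, and with it $\eta^k$, is surjective for every $k$.

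\emph{Step 4. Conclusion.} The group $A^d$ is torsion-free and is spanned by products of elements of $\fg$. Comparison with $A\otimes\C$ gives $(a_d)$. For large $\lambda$ and all $\mu$, the map $\eta^n:C^0_\mu(\cow(\lambda)\otimes P^{\otimes n})\to C_\mu^d(\lambda)$ is now the composition
\[
(P^{\otimes n})_{\mu-\lambda}\twoheadrightarrow(\Sym^n\fg)_{\mu-\lambda}=E^d(\wey(\mu),\cow(\lambda))\twoheadrightarrow C^d_\mu(\lambda).
\]
This proves $(c_d)$.

We claim that this composition kills every product $x\otimes y$ of weight vectors in which $y\in P$ has weight ${}\ge0$. Let $M'\subset P^{\otimes(n-1)}$ be the $B^\vee$-submodule spanned by the vectors of weight ${}\le\mu-\lambda$, and put $V'=\ind(\lambda\otimes M')$. By~\eqref{eqn:stable}, $x\otimes y$ comes from $C^0_\mu(V'\otimes P)$. Applying $\eta$ to the last factor sends it to $C^2_\mu(V')$. This group vanishes, because $V'$ is filtered by modules $\cow(\kappa)$ with $\kappa\le\mu$. The claim follows.

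Thus $C^d_\mu(\lambda)$ is generated by the monomials of degree $n$ and weight $\mu-\lambda$ in the negative weight vectors of $\fg$. By (C2), the number of these monomials equals its rank. So it is free, which is $(b_d)$.\qed

\subsection{The Steinberg module}\label{subsec:steinberg}

We return to $\bk=\F_p$. Since $A$ is torsion-free, the spectral sequence~\eqref{eqn:ss} holds over $\bk$, with $\Sym(\fg_\bk)$ in place of $A$. Let $q\ge2h-2$ be a power of $p$, and let $\St=\cow((q-1)\rho^\vee)$. This is a self-dual tilting module of dimension $q^{|\Phi^+|}$.

\begin{cor}\label{cor:steinberg}
If $V$ is tilting, then $\Sat(\St\otimes V)$ is parity.
\end{cor}

\begin{proof}
We first show that $\St\otimes\Sym^n\fg_\bk$ has a good filtration, by a Koszul argument like that of Andersen and Jantzen~\cite{aj}. A weight $\nu$ of $\bigwedge^i\fg_\bk$ is a sum of distinct coroots, so $\la\alpha,\nu\ra\ge-(2h-2)$ for every root $\alpha$. Thus $\la\alpha,(q-1)\rho^\vee+\nu\ra\ge-1$ for $\alpha$ simple, and $\St\otimes\bigwedge^i\fg_\bk$ has a good filtration. The Koszul complex is a left resolution of $\Sym^n\fg_\bk$ by the modules $\bigwedge^i\fg_\bk\otimes\Sym^{n-i}\fg_\bk$ with $i\ge1$. Since $\St$ is a summand of $\St^{\otimes3}$, the assertion follows by induction on $n$.

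Let $\til(\lambda)$ be a summand of $\St\otimes V$. By~\eqref{eqn:ss}, there are no morphisms of odd degree, in either direction, between $\cT(\lambda)$ and any tilting sheaf. Let $\cE$ be a Bott--Samelson sheaf with support $\overline{\Gr_\lambda}$. By Theorem~\ref{thm:bgmrr}, its perverse cohomology sheaves are tilting, and they lie in degrees of one parity. Some $\pH^i(\cE)$ has $\cT(\lambda)$ as a summand. The inclusion of this summand lifts to a map $\cT(\lambda)[-i]\to{}^p\tau_{\le i}\cE$, because the obstructions have odd degree. In the same way, the projection extends to a map ${}^p\tau_{\ge i}\cE\to\cT(\lambda)[-i]$. The resulting composition $\cT(\lambda)[-i]\to\cE\to\cT(\lambda)[-i]$ is the identity, so $\cT(\lambda)$ is parity.
\end{proof}

\section{Smith theory and the existence of torsion}
\label{sec:smith}

\begin{defn}
A coweight $\mu\in\bX$ is \emph{tame} for $G$ if the stalk at $t^\mu$ of every tilting sheaf has the expected parity.
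\end{defn}

This condition is $W$-invariant, and it depends only on the image of $\mu$ in the adjoint group. Our goal is the following result.

\begin{thm}\label{thm:wild}
Let $G$ be simple and adjoint. If $p$ is bad for $\Phi_\omega$, then no coweight in $\omega+Q^\vee$ is tame.
\end{thm}

\subsection{Localization}

Let $T_0\subset T$ be a subtorus, let $\Sigma$ be its $p$-torsion subgroup, and let $F$ be the fraction field of $H^\bullet_{T_0}(\pt)$. If a point is not fixed by $\Sigma$, its stabilizer is killed by a character not divisible by $p$. So by the localization theorem, restriction to the $\Sigma$-fixed points induces an isomorphism on $H^\bullet_{T_0,c}\otimes F$. By inspecting each $I$-orbit, we see that $\Gr^\Sigma=\Gr_H$, where $H=Z_G(\Sigma)^\circ$.

\begin{lem}\label{lem:levi}
Let $G$ be adjoint, and let $L$ be a standard Levi subgroup. Suppose that no root outside $\Phi_L$ has all its coefficients at the deleted nodes divisible by $p$. If $\mu$ is tame for $G$, then it is tame for $L$.
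\end{lem}

\begin{proof}
Take for $T_0$ the center of $L$. The hypothesis says that $H=L$. Let $V$ be tilting. Up to the shift that matches expected parities, the stalk at $t^\mu$ of the sheaf attached to $V|_{L^\vee}$ is $H^\bullet_c(X,\Sat V)$, where $X$ is the attracting fiber over $t^\mu$. Since $T_0$ acts trivially on $\Gr_L$, and equivariant structures on perverse sheaves are unique, we have
\[
H_{T_0,c}^\bullet(X,\Sat V)\cong H_c^\bullet(X,\Sat V)\otimes H^\bullet_{T_0}(\pt).
\]
The only $\Sigma$-fixed point of $X$ is $t^\mu$. So by localization, this stalk has the expected parity. Finally, $\til_L(\lambda)$ is a summand of the restriction of $\til(\lambda^+)$, where $\lambda^+$ is the dominant conjugate of $\lambda$.
\end{proof}

\subsection{Eight basic cases}

From now until \S\ref{subsec:reduction}, $G$ is simply connected, and $(G,p)$ is one of the pairs in Table~\ref{tab:cases}. Let $H\supset T$ be the subgroup with the indicated root system, which has type $A_{p-1}^m$. In each case $\Phi_H=\Phi\cap\Z\Phi_H$, and the center $\Sigma$ of $H$ is an elementary abelian $p$-group. Choose a subtorus $T_0$ with $p$-torsion subgroup $\Sigma$. Then $\Gr^\Sigma=\Gr_H$.

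\begin{table}[t]
\begin{tabular}{l|c|l|c|c|c}
$G$ & $p$ & $\Phi_H$ & $\dim V$ & $\dim V_0$ & $mp$\\ \hline
$C_n$ ($n\ge2$) & $2$ & $A_1^n$ (long) & $2n+2$ & $2$ & $2n$\\
$D_4$ & $2$ & $A_1^4$ & $30$ & $6$ & $8$\\
$F_4$ & $2$ & $A_1^4$ (long) & $26$ & $2$ & $8$\\
$G_2$ & $2$ & $A_1^2$ & $14$ & $2$ & $4$\\
$G_2$ & $3$ & $A_2$ (long) & $7$ & $1$ & $3$\\
$F_4$ & $3$ & $A_2^2$ & $52$ & $4$ & $6$\\
$E_6$ & $3$ & $A_2^3$ & $79$ & $7$ & $9$\\
$E_8$ & $5$ & $A_4^2$ & $248$ & $8$ & $10$\\ \hline
\end{tabular}
\bigskip
\caption{The basic cases}\label{tab:cases}
\end{table}

For a complex $\cF$ on $\Gr$ or on $\Gr_H$, let $e(\cF_{t^\nu})$ be the Euler characteristic of its stalk, and put
\[
\chi(\cF)=\sum_{\nu}e(\cF_{t^\nu})\exp(2\pi i\la\rho_H,\nu\ra/p).
\]

\begin{lem}\label{lem:negative}
There is a tilting module $V$ with $\chi(\Sat V)<0$.
\end{lem}

\begin{proof}
Let $V=\til(\theta)$, where $\theta$ is the highest short coroot in the rows marked ``long'' and the highest coroot in the other rows. The module $\wey(\theta)$ is simple, except for $C_n$, $D_4$ and $E_6$, where its radical is trivial of dimension $1$, $2$ and $1$ respectively (see~\cite{luebeck}). In these three cases, $V/\wey(\theta)$ is trivial of the same dimension. This gives the entries of the table.

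The Coxeter element of the $i$th factor of $H$ multiplies $\exp(2\pi i\la\rho_H,\nu\ra/p)$ by a $p$th root of unity, which records the class of $\nu$ in the fundamental group of that factor's adjoint form. So the weights outside $Q_H^\vee$ contribute zero in total. The nonzero weights of $V$ in $Q_H^\vee$ are the coroots of $H$, each with multiplicity one. Each factor of $H$ contributes $\sum_{1\le a\ne b\le p}\exp(2\pi i(a-b)/p)=-p$. Hence $\chi(\Sat V)=\dim V_0-mp<0$.
\end{proof}

\begin{lem}\label{lem:conjugate}
Every $\mu\in Q^\vee$ has a $W$-conjugate in $Q^\vee_H$.
\end{lem}

\begin{proof}
For $C_n$ and $(G_2,3)$, the two lattices are equal. For $D_4$ and $(F_4,2)$, the claim is that four integers with even sum can be split into two pairs with even sums. For $(G_2,2)$, the group $W$ is transitive on the nonzero vectors of $Q^\vee/2Q^\vee$, and $Q^\vee_H$ has index $2$.

For $(F_4,3)$, $E_6$ and $E_8$, the lattice $Q_H^\vee$ is the kernel of a linear form $\ell:Q^\vee\to\F_p$. It has $N=16$, $40$ and $12096$ conjugates respectively, so $p\nmid N$. Let $\Pi=\sum\ell^{p-1}$, with one term for each conjugate. This is a $W$-invariant form of degree $p-1$, and $\Pi(\mu)$ counts, modulo $p$, the conjugates that do not contain $\mu$. It suffices to show that $\Pi=0$.

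The lattice $Q_H^\vee$ contains a proportion $1/(p+1)$ of the coroots of each length. So $\Pi$ takes the value $Np/(p+1)=0$ on every coroot. If $p=3$, then $\Pi$ is a quadratic form that vanishes on the sum of the simple coroots along any path in the Dynkin diagram, so $\Pi=0$. For $E_8$, invariance under $W(D_8)$ gives $\Pi=a\sum\mu_i^4+b\sum_{i<j}\mu_i^2\mu_j^2$. Evaluating at $(1,1,0,\dots,0)$ and $(\frac12,\dots,\frac12)$ gives $2a+b=8a+28b=0$. Hence $a=b=0$ in $\F_5$.
\end{proof}

\subsection{Jordan blocks}

Let $c\in H^2_\Go(\Gr)$ be the Chern class of the ample generator of the Picard group. For $\cF\in D_\Go(\Gr)$, consider the $F[c]$-module
\[
\V(\cF)=H^\bullet_{T_0}(\Gr,\cF)\otimes F.
\]
The functor $\V$ is monoidal, and $c$ acts on a tensor product by $c\otimes1+1\otimes c$. This follows by identifying $\Gr$ with a based loop group, which turns twisted products into external products (see~\cite{gin,yz}). The functor $\V$ takes a triangle of complexes with even global cohomology to a short exact sequence.

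Suppose that $\Sigma$ acts trivially on a $T_0$-variety $X$ with even cohomology. Then there is a natural ring isomorphism $H_{T_0}^\bullet(X)\cong H^\bullet(X)\otimes H^\bullet_{T_0}(\pt)$, because the characters of $T_0/\Sigma$ become divisible by $p$ on $T_0$. In these terms, the restriction of $c$ to $\Gr_H$ is $\bar c+a$, where $\bar c\in H^2(\Gr_H)$ and $a\in H^2_{T_0}(\pt)$ is locally constant.

Each component of $\Gr_H$ is a product of $m$ components of $\Gr_{\mathrm{PGL}_p}$. We have $\bar c=\sum d_ic_i$, where $c_i$ is the ample generator on the $i$th factor, and $d_i$ is the ratio of the squared length of a long root to that of a root in this factor. In each row of the table, $d_i$ is prime to $p$. The class $c_i^p$ is primitive, and it vanishes on the minuscule orbit $\PP^{p-1}$, whose homology generates the Pontryagin ring~\cite{bott}. Hence $c_i^p=0$, and $\bar c^{\,p}=0$.

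By localization, $\V(\cF)$ is therefore a module over
\[
R=F[c]\Big/\prod_{a\in H^2_{T_0}(\pt)}(c-a)^p.
\]
This is a finite-dimensional Hopf algebra in which $c$ is primitive. A module is projective if and only if all its Jordan blocks have size $p$. We will use the stable category of $R$, which is triangulated. Let $b(\cF)$ be the number of Jordan blocks of size ${}<p$ in $\V(\cF)$.

\begin{lem}\label{lem:count}
If $\cE$ is a Bott--Samelson sheaf, then $b(\cE)=\chi(\cE)$.
\end{lem}

\begin{proof}
Write $\cE=f_*\ubk_Y$. The variety $Y^\Sigma$ is smooth and projective, so $\cE'=f_*\ubk_{Y^\Sigma}$ is an even complex on $\Gr_H$. By localization, $\V(\cE)=H^\bullet(\cE')\otimes F$. We also have $\chi(\cE)=\chi(\cE')$, since the Euler characteristic of either stalk at $t^\nu$ counts the $T$-fixed points over $t^\nu$.

By Theorem~\ref{thm:good}, each indecomposable summand of $\cE'$ is a shift of some $\cT(\lambda_1)\boxtimes\dots\boxtimes\cT(\lambda_m)$. If all $\lambda_i$ are zero, it is a skyscraper at $t^0$, and it contributes $1$ to both sides. Suppose that some $\lambda_i$ is nonzero. The module $\til(\lambda_i)$ is a summand of a positive tensor power of the natural $\mathrm{SL}_p$-module, because each fundamental module is. Now $H^\bullet(\PP^{p-1})$ is free over $\bk[c_i]/(c_i^p)$. So the cohomology of our summand is graded free over $\bk[\bar c]/(\bar c^{\,p})$, and it contributes $0$ to $b$. Its contribution to $\chi$ is a multiple of the sum of the $p$th roots of unity, which is also $0$.
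\end{proof}

Let $\sZ\subset D_\Go(\Gr)$ be the closure under extensions of the even shifts of tilting sheaves. It is stable under convolution. By Theorem~\ref{thm:bgmrr}, it contains the Bott--Samelson sheaves and their perverse truncations.

Fix $\mu\in Q_H^\vee$. Let $Y^\circ=\Go\times^IIt^\mu$, with its map $f$ to $\Gr$, and put $\cY=f_!\ubk_{Y^\circ}$.

\begin{lem}\label{lem:nonprojective}
The $R$-module $\V(\cY)$ is not projective.
\end{lem}

\begin{proof}
The variety $Y^\circ$ is an affine bundle over $G/B$, so $\V(\cY)\cong H^\bullet((G/B)^\Sigma)\otimes F$. The class $c$ acts through the character $\pm(\mu,-)$ of $T$, where $(\ ,\ )$ is the invariant form for which short coroots have squared length $2$. This character lies in $\Z\Phi_H$. The component of $(G/B)^\Sigma$ through the base point is the flag variety of $H$. Its cohomology is $J^{\otimes m}$, where $J=\bk[x_1,\dots,x_p]/(e_1,\dots,e_p)$ and the $e_i$ are the elementary symmetric polynomials.

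The derivation $D=\sum\partial/\partial x_i$ descends to $J$, and satisfies $D^p=0$ and $Dx_1=1$. So $J$ is free over $J_0=\ker D$, with basis $1,x_1,\dots,x_1^{p-1}$, and $\dim J_0=(p-1)!$. The roots $x_i-x_j$ lie in $J_0$. Thus $J_0^{\otimes m}\otimes F$ is an $R$-module summand of $\V(\cY)$, and its dimension is prime to $p$.
\end{proof}

The next construction is similar to that of Rickard's idempotent modules~\cite{rickard}.

\begin{lem}\label{lem:approx}
Let $\cX\to\cE\xrightarrow{\phi}\delta\to$ be a distinguished triangle with $\cX\in\sZ$, such that $\V(\phi)$ factors through a projective $R$-module. Then there is a morphism $g:\cY\to\cZ$, with $\cZ\in\sZ$, such that $\V(g)$ is a split monomorphism in the stable category.
\end{lem}

\begin{proof}
A Bott--Samelson resolution compactifies $Y^\circ$ by a divisor with normal crossings. Resolve the extension by zero of $\ubk_{Y^\circ}$ by the constant sheaves on the intersections of the components of this divisor, and push forward to $\Gr$. We obtain triangles
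\[
\cY^i\to\cE^i\xrightarrow{u}\cY^{i+1}\to\qquad(0\le i\le r),
\]
where $\cY^0=\cY$, $\cY^{r+1}=0$, and each $\cE^i$ is a sum of Bott--Samelson sheaves. Each $\cY^i$ has even global cohomology, because it comes from a sheaf that is constant along strata which are affine bundles over $G/B$.

We construct morphisms $g^i:\cY^i\to\cZ^i$ with the required property by descending induction, starting from $\cZ^{r+1}=0$. Define $\cZ^i$ and $g^i$ by completing to a morphism of triangles
\[
\begin{array}{ccccc}
\cY^i&\longrightarrow&\cE^i&\xrightarrow{\ \ u\ \ }&\cY^{i+1}\\
\downarrow&&\downarrow&&\downarrow\\
\cZ^i&\longrightarrow&\cE^i\oplus(\cZ^{i+1}\star\cE)&\xrightarrow{(g^{i+1}u,\ \mathrm{id}\star\phi)}&\cZ^{i+1}.
\end{array}
\]
The object $\cZ^i$ is an extension of $\cE^i$ by $\cZ^{i+1}\star\cX$, so it lies in $\sZ$. Applying $\V$ gives a morphism of triangles in the stable category, where $\V(\mathrm{id}\star\phi)=0$. So the projection onto $\V(\cE^i)$ and a retraction of $\V(g^{i+1})$ extend to a morphism of triangles in the opposite direction. The composition is the identity on two terms, hence an isomorphism on $\V(\cY^i)$.
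\end{proof}

\begin{prop}\label{prop:basic}
In the cases of Table~\ref{tab:cases}, no $\mu\in Q^\vee$ is tame.
\end{prop}

\begin{proof}
Suppose that $\mu$ is tame. By Lemma~\ref{lem:conjugate}, we may assume that $\mu\in Q^\vee_H$. Up to an even shift, $\Hom^\bullet(\cY,\cF)$ is the $T$-equivariant cohomology of the costalk of $\cF$ at $t^\mu$. Tilting sheaves are self-dual, so $\Hom(\cY,\cZ[1])=0$ for all $\cZ\in\sZ$.

First, \emph{no triangle as in Lemma~\ref{lem:approx} exists}. If one did, the morphism $g$ would lift to $\cZ\star\cE$, since the obstruction lies in $\Hom(\cY,\cZ\star\cX[1])$. Then $\V(g)$ would be zero in the stable category, contradicting Lemma~\ref{lem:nonprojective}.

Second, \emph{for any triangle $\cX\to\cE\xrightarrow{\phi}\delta\to$ with $\cX\in\sZ$, the map $\V(\phi)$ splits}. Otherwise the linear form $\V(\phi)$ vanishes on $\ker c$, so it equals $\psi\circ c$ for a linear form $\psi$ with $\psi\circ c^2=0$. Put $\Psi=\psi^{\otimes(p-1)}$. Then
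\[
\Psi\circ c^{p-1}=(p-1)!\,\V(\phi)^{\otimes(p-1)}\qquad\text{and}\qquad\Psi\circ c^p=0.
\]
So $\V(\phi^{\star(p-1)})$ factors through the projective module $F[c]/(c^p)$, by means of the map $v\mapsto\sum_{j<p}\Psi(c^{p-1-j}v)c^j$. The fiber of $\phi^{\star(p-1)}$ is an iterated extension of the objects $\cE^{\star j}\star\cX$, so it lies in $\sZ$. This contradicts the first claim.

Third, let $\cX\to\cE\to\cT\to$ be a triangle in which $\cX\in\sZ$ and $\cT$ is an even shift of a tilting sheaf. Convolve it with the dual object $\cT^*$, and pull back along the coevaluation $\delta\to\cT\star\cT^*$. By the second claim, the coevaluation lifts to an element of $\V(\cE)\otimes\V(\cT)^*$ killed by $c$. In other words, $\V(\cE)\to\V(\cT)$ splits.

Apply this to the perverse truncations of a Bott--Samelson sheaf $\cE$. We obtain $b(\cE)=\sum_ib(\pH^i(\cE))$. The function $\chi$ is additive as well. Take $\cE$ with support $\overline{\Gr_\lambda}$. Lemma~\ref{lem:count} and induction on $\lambda$ now give $\chi(\cT(\lambda))=b(\cT(\lambda))\ge0$ for every $\lambda$. This contradicts Lemma~\ref{lem:negative}.
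\end{proof}

\subsection{Proof of Theorem~\ref{thm:wild}}\label{subsec:reduction}

We go through the entries of Table~\ref{tab:primes} that are not covered by Proposition~\ref{prop:basic}. In each case we replace $\mu$ by a conjugate and apply Lemma~\ref{lem:levi}. That lemma allows us to delete any node whose coefficient in the highest root is less than $p$.

\emph{Type $B_n$, $n\ge3$, $p=2$.} Two coordinates of $\mu\in\Z^n$ have the same parity. Move them to the end, and delete the first node repeatedly. We reach an element of the coroot lattice of $B_2=C_2$.

\emph{Type $D_n$, $n\ge5$, $p=2$, $\mu\in\Z^n$.} Some four coordinates have an even sum. In the same way we reach an element of the coroot lattice of $D_4$.

\emph{Type $E_6$, $p=2$.} Let $L$ be a standard Levi subgroup of type $D_5$, and let $\varpi$ be the fundamental weight of $G$ at the deleted node. Pairing with $3\varpi$ identifies $\bX/Q_L^\vee$ with $\Z$, and this group surjects onto $\pi_1(L_{\mathrm{ad}})=\Z/4$. So $\mu$ has integral coordinates for $D_5$ if and only if $\la3\varpi,\mu\ra$ is even. There are three conjugates of $\varpi$ with sum zero, so this holds for some conjugate of $\mu$.

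\emph{Type $E_7$.} Let $L$ have type $E_6$. For $p=2$, the previous case applies to every $\mu$. For $p=3$, let $\varpi$ be the minuscule weight of $G$. As above, $\mu$ maps to the coroot lattice of $L$ if and only if $3$ divides $\la2\varpi,\mu\ra$. The orbit of $\varpi$ consists of $28$ pairs $\pm\varpi'$, and
\[
\sum_{\pm\varpi'}\la2\varpi',\mu\ra^2=24(\mu,\mu)\equiv0\pmod 3.
\]
Since $28\equiv1\pmod3$, one of the terms is divisible by $3$.

\emph{Type $E_8$.} For $p=3$, delete the last node to reach $E_7$. For $p=2$, delete the last two nodes to reach $E_6$. This is allowed because the nonzero pairs of coefficients of positive roots at these two nodes are $(1,0)$, $(0,1)$, $(1,1)$, $(2,1)$, $(3,1)$ and $(3,2)$.\qed

\section{Proofs of the main theorems}
\label{sec:proofs}

Each component of $\Gr$ is isomorphic, as a stratified space, to a product of components of affine Grassmannians of simple adjoint groups. The standard and tilting sheaves are external products of those of the factors.

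\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:parity}(1)]
We may assume that $G$ is simple and adjoint. Suppose that $p$ is good for $\Phi_\omega$. If $p$ is good for $\Phi$, the tilting sheaves are parity by Theorem~\ref{thm:good}. If not, Table~\ref{tab:primes} shows that we are in one of the two cases of \S\ref{sec:minuscule}, after applying triality in type $D_4$. The tilting sheaves on our component are then parity by Proposition~\ref{prop:reachable}.

Next, suppose that the tilting sheaves on the component are parity. Each $\cI_!(\lambda,\F_p)$ on the component has a finite right resolution by such sheaves. So Proposition~\ref{prop:resolution} and~\eqref{eqn:uct} give condition~(2), which implies~(3).

Finally, assume (3). By~\eqref{eqn:uct}, and because tilting modules have Weyl filtrations, $\mu$ is tame. By Theorem~\ref{thm:wild}, $p$ is good for $\Phi_\omega$.
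\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound} and Theorem~\ref{thm:parity}(2)]
We may assume that $G$ is semisimple and adjoint. If $\lambda-(q-1)\rho^\vee$ is dominant, then $\til(\lambda)$ is a summand of $\St\otimes\til(\lambda-(q-1)\rho^\vee)$. So $\cT(\lambda)$ is parity by Corollary~\ref{cor:steinberg}.

Now let $\lambda$ be arbitrary. Let $V$ be the integral Weyl module of highest weight $(q-1)\rho^\vee$, and put $M=V\otimes V^*\otimes\wey(\lambda)$. Then $M\otimes\F_p$ has a finite right resolution by modules of the form $\St\otimes V'$ with $V'$ tilting. By Corollary~\ref{cor:steinberg}, Proposition~\ref{prop:resolution} and~\eqref{eqn:uct}, the stalks of $\Sat M$ have no $p$-torsion. The coevaluation and the trace give maps
\[
\cI_!(\lambda,\Z)\to\Sat M\to\cI_!(\lambda,\Z),
\]
whose composition is multiplication by the rank $q^{|\Phi^+|}$ of $V$. This proves Theorem~\ref{thm:bound}(1).

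For part (2), the stalks of $\cI_!(\lambda,\Z)$ lie in degrees ${}\ge-\dim\Gr_\lambda$. By duality, $C^d_{\lambda-\beta}(\lambda)=0$ for $d>\la2\rho,\beta\ra+1$. For large $\lambda$, the finitely many remaining groups are torsion-free by the statements $(b_d)$ of \S\ref{sec:ext}. Dualizing again gives the result.
\end{proof}

\begin{rmk}\label{rmk:exponent}
In the cases of \S\ref{sec:minuscule}, the same argument works with a minuscule module in place of $V$, by Proposition~\ref{prop:reachable}. So all the torsion is killed by $2^n$ in type $C_n$ and by $2^{n-1}$ in type $D_n$, and the $3$-primary torsion in type $E_6$ is killed by $27$. These bounds are much smaller than the general one.
\end{rmk}

\end{document}
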